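\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{defi}[theo]{Definition}
\newtheorem{notation}[theo]{Notation}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\Ker}{{\rm Ker}\,}

\title{Homological and numerical equivalence agree on products with a maximally degenerating variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $X$ be a very general hypersurface of dimension $n$ and degree $\geq n+2$ in characteristic $p$. We show that if $W$ has dimension $\leq n+3$ and satisfies Grothendieck's standard conjectures, then so does $X\times W$. The same holds for ${\rm dim}\,W\leq 4$ when $X$ is a very general curve, a very general principally polarized abelian variety, or any elliptic curve with transcendental $j$-invariant. In particular, numerical equivalence and $\ell$-adic homological equivalence coincide, for every $\ell\neq p$, on the product of such an $X$ with an arbitrary surface.
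\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $\ell\neq p$ be a prime. Unless otherwise stated, varieties are smooth, projective and connected. We write $H^*(V)$ for \'etale cohomology with coefficients in $\Ql$, omit Tate twists, and denote by $A^r(V)\subset H^{2r}(V)$ the $\Q$-span of the classes of cycles of codimension $r$. If $V$ has dimension $m$ and $h$ is an ample class, the primitive cohomology is
$$P^a(V)=\Ker(h^{m-a+1}:H^a(V)\rightarrow H^{2m-a+2}(V)),\quad a\leq m.$$
The problem studied here is the following conjecture, usually called $D$ (see \cite{grothendieck}, \cite{kleiman}).

\begin{conj}\label{conjD}
A cycle on $V$ which is numerically equivalent to $0$ has zero class in $H^*(V)$.
\end{conj}

Grothendieck's way to reach it goes through two other statements.

\begin{conj}\label{conjst}
(i) (Lefschetz type.) For $a\leq m$, the inverse of $h^{m-a}:H^a(V)\rightarrow H^{2m-a}(V)$ is induced by an algebraic cycle with rational coefficients.

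(ii) (Hodge type.) For $2r\leq m$ and any nonzero $\gamma\in A^r(V)\cap P^{2r}(V)$, one has $(-1)^r\gamma^2h^{m-2r}>0$.
\end{conj}

We say that $(V,h)$ {\it satisfies the standard conjectures} if (i) and (ii) hold. Conjecture \ref{conjD} then holds for $V$ by \cite[\S 3]{kleiman}. For this implication it is essential that the inequality in (ii) be strict for every nonzero {\it cohomology class}. The weak inequality, which is the numerical version of (ii), says nothing about numerically trivial cycles.

Conjecture \ref{conjD} is true for divisors \cite{matsusaka}. In characteristic $0$ it is true in dimension $\leq4$ and for abelian varieties \cite{lieberman}, because (ii) is provided by Hodge theory. In characteristic $p$ it is open already for the product of two surfaces, and lifting the variety does not help, since cycles need not lift. Most of what is known concerns abelian varieties and varieties related to them. Clozel \cite{clozel} proves Conjecture \ref{conjD} for an abelian variety over a finite field and a set of primes $\ell$ of positive density. Milne \cite{milne} deduces (ii) for abelian varieties from the Hodge conjecture for those of CM type. Ancona \cite{ancona} proves the numerical version of (ii) for abelian fourfolds, further cases being obtained in \cite{koshikawa}, \cite{agugliaro}, and Broe \cite{broe} has recently proved Conjecture \ref{conjD} for abelian fourfolds. The square of a $K3$ surface is treated by Ito, Ito and Koshikawa \cite{iik}.

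We consider products $X\times W$ where $X$ can be made to degenerate, while nothing is asked of the moduli, the liftings or the motive of $W$. Each one-parameter degeneration of $X$ has a monodromy logarithm $N$, and $N^{a+1}=0$ on $H^a(X)$. We call {\it toric part} of $H^a(X)$ the subspace
$$T^a(X)=\sum_N\im(N^a:H^a(X)\rightarrow H^a(X)),$$
the sum being over all degenerations (see Definition \ref{deftoric}). The main result is as follows.

\begin{theo}\label{theomain}
Let $(X,l)$ be a polarized variety satisfying Conjecture \ref{conjst} (i), with $P^a(X)\subset T^a(X)$ for all $a>0$. Let $\nu\geq1$ be such that $P^a(X)=0$ for $0<a<\nu$. If $(W,h)$ satisfies the standard conjectures and ${\rm dim}\,W\leq\nu+3$, then $(X\times W,l+h)$ satisfies the standard conjectures. In particular Conjecture \ref{conjD} holds for $X\times W$.
\end{theo}

The hypothesis on $X$ is satisfied by many familiar varieties. Here ``very general'' means that the parameter point is generic over a finitely generated field of definition of the family.

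\begin{prop}\label{propex}
For every $\ell\neq p$, Theorem \ref{theomain} applies to the following varieties $X$.

(a) Very general complete intersections of dimension $n\geq1$ in projective space, one of whose degrees is $\geq n+2$. Here $\nu=n$.

(b) Elliptic curves with $j$-invariant not in $\overline{\F}_p$, very general curves, and very general principally polarized abelian varieties of any dimension. Here $\nu=1$.
\end{prop}

For hypersurfaces, the condition in (a) only excludes the Fano ones. We get unconditional statements as soon as $W$ has small dimension.

\begin{coro}\label{corointro}
Let $X$ be as in Proposition \ref{propex}. Let $W$ be any surface, any product of a surface and a curve, any abelian threefold, or any complete intersection threefold. Then on $X\times W$ numerical equivalence coincides with $\ell$-adic homological equivalence for every $\ell\neq p$.
\end{coro}
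{\bf Proof.} Conjecture \ref{conjst} (i) holds for these varieties $W$ by \cite[\S 2 and its appendix]{kleiman}. As ${\rm dim}\,W\leq3$, part (ii) only involves divisors, so it follows from the Hodge index theorem and \cite{matsusaka}.
\cqfd

This settles for instance Conjecture \ref{conjD} for $S\times S'$, where $S\subset\PP^3$ is a very general surface of degree $\geq4$ and $S'$ is any surface. The second factor is allowed to depend on the first, and this is the case of interest: $S'$ may be a cover of $S$, or a resolution of any surface in $S\times S$.

Theorem \ref{theomain} will be deduced from a strict inequality of Castelnuovo--Severi type, in which no conjecture is assumed.

\begin{theo}\label{theoineq}
Let ${\rm dim}\,X=n\geq1$ and ${\rm dim}\,W=n+2j$, with $j=0$ or $1$. Let $\Gamma\in A^{n+j}(X\times W)$ be a nonzero class which belongs to $T^n(X)\otimes H^{n+2j}(W)$. If $j=1$, assume that $h\Gamma=0$ for some ample class $h$ on $W$. Then
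$$(-1)^{n+j}\,\Gamma^2>0.$$
\end{theo}

To prove it, we spread out $X$, $W$ and $\Gamma$ over a parameter space and go to the boundary. There the toric classes of $X$ become combinations of points of the special fibre, and $\Gamma$ takes them to points or to divisors on surfaces, for which strict positivity is known. Such use of the strata goes back to Grothendieck's monodromy pairing \cite[IX]{sga7} and to Rapoport and Zink \cite{rz}. Our Proposition \ref{propsign} is an instance of the polarization arguments of \cite{gn}, \cite{msaito}, and is closest to Ito's work on threefolds \cite{ito3}; in these papers the goal is to control the monodromy filtration. The action of correspondences on the strata is due to T. Saito \cite{tsaito}. A difficulty comes from the fact that semistable models exist only after an alteration, on which $h$ is no longer ample. We deal with it using the decomposition theorem, in the spirit of de Cataldo and Migliorini \cite{dcm}.

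\begin{rema}{\rm We do not prove Conjecture \ref{conjD} in general. In particular, if $X$ is defined over $\overline{\F}_p$ then $T^a(X)=0$ for $a>0$, and our results say nothing about $X\times W$.}
\end{rema}

Section \ref{sec1} collects the formal properties of the toric part. Theorems \ref{theoineq} and \ref{theomain} are proved in Section \ref{sec2}. In Section \ref{sec3} we prove Proposition \ref{propex} and give statements valid for $W$ of any dimension.

\section{Remarks on the toric part of cohomology}\label{sec1}

Let $K\subset k$ be a finitely generated field over which $X$ is defined. Let $v$ be a divisorial valuation of $K$, that is, the valuation given by a prime divisor on a normal variety over $\F_p$ with function field $K$, and let $\bar v$ be an extension of $v$ to $\overline{K}$. The inertia group of $\bar v$ acts quasi-unipotently on $H^*(X)$. We denote by $N_{\bar v}$ the logarithm of its unipotent part. It is defined up to a scalar, the same for all varieties. It is a derivation for the cup-product, kills algebraic classes, and commutes with algebraic correspondences.

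\begin{defi}\label{deftoric}
$T^a(X)\subset H^a(X)$ is the sum of the images of the operators $N_{\bar v}^a$, for all $K$ and $\bar v$ as above.
\end{defi}

If $K'\supset K$ is finitely generated, $\bar v$ extends to a valuation $\bar v'$ of $\overline{K'}$ which is divisorial on $K'$: take the Gauss extension along a transcendence basis, then any extension of it. The ramification index of $v'$ over $v$ is finite, so $N_{\bar v'}$ is a nonzero multiple of $N_{\bar v}$. Hence any one large enough field $K$ suffices in the definition, and $T^a(X)$ is stable under the Galois group of any finitely generated field of definition. It is also preserved by pull-backs.

\begin{lemm}\label{lenondeg}
If ${\rm dim}\,X=n$, the intersection pairing $\langle\,,\rangle$ is nondegenerate on $T^n(X)$.
\end{lemm}
{\bf Proof.} Put $T=T^n(X)$ and $T_0=T\cap T^\perp$. As each $N=N_{\bar v}$ is skew for the pairing, $N^n$ vanishes on $T^\perp$. The group ${\rm Gal}(\overline{K}/K\overline{\F}_p)$ contains the inertia groups and acts semisimply by \cite[3.4]{weil2}. So we have invariant decompositions $T=T_0\oplus T_1$ and $H^n(X)=T\oplus T_2$. Now $N^nT_0=0$ and $N^nT_2\subset T\cap T_2=0$. Thus $\im N^n\subset T_1$ for all $\bar v$, and $T_0=0$.
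\cqfd

We will need weights, and for this reason we pass to local fields. Suppose given $\bar v$ and finitely many varieties and cycles over $K$. Choose a smooth affine variety $\overline{B}$ over $\F_p$ with function field $K$, on which $v$ is given by a prime divisor $\Delta$. After shrinking $\overline{B}$ around the generic point of $\Delta$, our varieties and cycles extend to smooth projective families over $B=\overline{B}\setminus\Delta$ and to cycles on these families.

\begin{lemm}\label{lelocal}
There is a dense open set $\Delta^0\subset\Delta$ with the following property. Let ${\rm Spec}\,\F_q[[t]]\rightarrow\overline{B}$ send the closed point to $\Delta^0$ and the generic point to $B$. Then the cohomology of the geometric fibres over $\F_q((t))$ can be identified with that of the given varieties, compatibly with cup-products and the given cycle classes, in such a way that the monodromy logarithm is a nonzero multiple of $N_{\bar v}$.
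\end{lemm}
{\bf Proof.} The cohomology groups form lisse sheaves on $B$. After a finite \'etale Galois cover of $B$, their monodromy group is pro-$\ell$, so they are tamely ramified. Choose $\Delta^0$ so that the normalization of $\overline{B}$ in this cover and its reduced boundary are smooth over $\Delta^0$. By Abhyankar's lemma, at such a boundary point the local monodromy factors through $\mathbb{Z}_\ell(1)$. For a suitable choice of path, the two inertia groups to be compared both map onto open subgroups of this group.
\cqfd

\section{Proof of Theorems \ref{theoineq} and \ref{theomain}}\label{sec2}

\subsection{Generalities on semistable models}

Let $R=\F_q[[t]]$, with fraction field $F$. Let $\mathcal{V}$ be a projective strictly semistable $R$-scheme of relative dimension $m$, with geometric generic fibre $V$ and geometric special fibre $Y$. We order the components of $Y$ and denote by $Y^{(r)}$ the disjoint union of the intersections of $r+1$ of them. It is smooth projective of dimension $m-r$, or empty. Let
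$$\rho:H^s(Y^{(r)})\rightarrow H^s(Y^{(r+1)}),\qquad \tau:H^s(Y^{(r+1)})\rightarrow H^{s+2}(Y^{(r)})$$
be the alternating sums of the restriction maps and of the Gysin maps. They have square zero and are adjoint to each other. We will use the following results.

\medskip

(A) (\cite{rz}, \cite[\S 2]{tsaito}.) The complex of nearby cycles $\Psi=R\Psi\Ql$ is perverse up to shift. It carries the monodromy filtration $M$ of $N$, which gives a Galois equivariant spectral sequence
$$E_1^{a,b}=H^{a+b}(Y,{\rm Gr}^M_{-a}\Psi)=\bigoplus_{i\geq{\rm max}(0,-a)}H^{b-2i}(Y^{(a+2i)})\ \Rightarrow\ H^{a+b}(V).$$
The direct sum comes from a canonical decomposition of ${\rm Gr}^M_{-a}\Psi$ into shifted constant sheaves on the strata. On each summand $d_1=\pm\rho\pm\tau$. The term $E_1^{a,b}$ has weight $b$, so the sequence degenerates at $E_2$. With the usual normalization, $N^r$ induces the identity $E_1^{-r,b+r}\rightarrow E_1^{r,b-r}$.

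(B) (\cite[1.8.4]{weil2}, \cite{itoeq}.) As $F$ has characteristic $p$, the map $N^r:E_2^{-r,b+r}\rightarrow E_2^{r,b-r}$ is an isomorphism.

(C) (\cite[Proposition 2.20]{tsaito}.) Let $\mathcal{V}'$ be another such scheme, of the same relative dimension. A degree preserving map $H^*(V')\rightarrow H^*(V)$ given by an algebraic correspondence over $F$ is induced by a morphism of spectral sequences, which on $E_1$ is the direct sum of maps $H^*(Y'^{(r)})\rightarrow H^*(Y^{(r)})$ given by algebraic correspondences with rational coefficients.

(D) (\cite[Theorem 6.5]{dejong}, \cite[\S 1]{tsaito}.) After a finite extension of $F$, any projective flat model of a variety over $F$ has an alteration which is projective and strictly semistable, with geometrically connected generic fibre. After a further finite extension, strict semistability can be restored by a projective modification which does not change the generic fibre.

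\medskip

We enlarge $F$ so that all the objects under consideration are defined over it, and we choose a lift of Frobenius. It splits the weight filtration: $H^s(V)=\oplus_{0\leq b\leq2s}H^s(V)_b$, with $H^s(V)_b=E_2^{s-b,b}$. Cup-products and algebraic correspondences are homogeneous for this grading, and $N$ has degree $-2$. Together with (D) and Lemma \ref{lelocal}, this recovers the fact that $N_{\bar v}^{s+1}=0$ on $H^s$ of any variety.

\begin{notation}\label{notation}{\rm Fix $n\geq1$. For $j=0,1$, let
$$Z^j(\mathcal{V})=\{D\in A^j(Y^{(n)}),\ \rho D=0,\ \tau D=0\}.$$
This is a finite dimensional $\Q$-vector space. As $H^{2j}(Y^{(n)})$ is the summand $i=n$ of $E_1^{-n,2n+2j}$, any $D\in Z^j(\mathcal{V})$ is a $d_1$-cocycle. We denote its class by $[D]\in H^{n+2j}(V)_{2n+2j}$.}
\end{notation}

We have $E_1^{-n,2n}=H^0(Y^{(n)})$ and $E_1^{-n-1,2n}=0$. Since the N\'eron--Severi group tensored with $\Ql$ injects into $H^2$, the kernel of $d_1$ on $H^0(Y^{(n)})$ is defined over $\Q$. Therefore
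\begin{equation}\label{eqtop}
H^n(V)_{2n}=Z^0(\mathcal{V})\otimes\Ql.
\end{equation}
If $\omega$ is the class of a line bundle on $\mathcal{V}$, cup-product with $\omega$ acts on the spectral sequence. Thus for $c\in Z^0(\mathcal{V})$ we have $\omega c\in Z^1(\mathcal{V})$ and $[\omega c]=\omega[c]$.

\begin{lemm}\label{lepairing}
There is $\epsilon\in\Ql^*$, independent of $j$ and $\mathcal{V}$, such that if $m=n+2j$, then
$$\langle[D],N^n[D']\rangle=\epsilon\,D\cdot D'\quad\mbox{for all }D,\,D'\in Z^j(\mathcal{V}),$$
where $D\cdot D'\in\Q$ is the intersection number on $Y^{(n)}$.
\end{lemm}
{\bf Proof.} Let $K_Y$ be the dualizing complex of $Y$. The intersection pairing on $H^*(V)$ is induced by a perfect pairing $\Psi\otimes\Psi\rightarrow K_Y[-2m]$ (see \cite[4.2]{illusie}), for which $N$ is skew. The filtration $M$ is thus self-dual, and the pairing between $M_n\Psi$ and $M_{-n}\Psi$ comes from a perfect pairing between ${\rm Gr}^M_n\Psi$ and ${\rm Gr}^M_{-n}\Psi$. By degeneration at $E_2$, the classes $D,\,D'\in H^m(Y,{\rm Gr}^M_n\Psi)$ lift to $H^m(Y,M_n\Psi)$. Hence $\langle[D],N^n[D']\rangle$ is computed by the perfect form $\langle\,\cdot\,,N^n\cdot\,\rangle$ on ${\rm Gr}^M_n\Psi$.

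The complex ${\rm Gr}^M_n\Psi$ is the sum of the $\mathbb{Q}_{\ell,I}[-n]$, for $I$ a connected component of $Y^{(n)}$, and of terms with support of smaller dimension. There are no nonzero maps between simple perverse sheaves with different supports. So each $\mathbb{Q}_{\ell,I}[-n]$ is orthogonal to the other summands, and on it the form is a nonzero constant $\epsilon_I$ times the fundamental class $\mathbb{Q}_{\ell,I}[-2n]\rightarrow K_Y[-2m]$.

This constant can be computed near a general point of $I$. There $\mathcal{V}$ is smooth over
$${\rm Spec}\,R[x_0,\ldots,x_n]/(x_0\cdots x_n-t),$$
the $x_i$ being ordered like the components through $I$. The complex $\Psi$, its pairing, the operator $N$, the decomposition in (A) and the fundamental classes are all compatible with smooth pull-back. So $\epsilon_I$ is the constant attached to the origin of this one scheme. Finally $D$ and $D'$ have even degree, so that passing to cohomology introduces no sign depending on $j$.
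\cqfd

\begin{lemm}\label{lecorr}
Let $\mathcal{X}$ and $\mathcal{V}$ be projective and strictly semistable, of relative dimensions $n$ and $n+2j$. If $f:H^n(X)\rightarrow H^{n+2j}(V)$ is induced by an algebraic cycle over $F$, then $f[Z^0(\mathcal{X})]\subset[Z^j(\mathcal{V})]$.
\end{lemm}
{\bf Proof.} For $j=0$ this is contained in (C). For $j=1$, let $\xi$ be the hyperplane class of $\PP^2$, and define $g:H^*(X\times\PP^2)\rightarrow H^*(V)$ as the composition of $x\mapsto pr_{X*}(\xi x)$ with the given correspondence. Then $g$ preserves degrees and $f(\alpha)=g(\xi\,pr_X^*\alpha)$. The filtered complex of nearby cycles of $\mathcal{X}\times\PP^2$ is pulled back from $\mathcal{X}$, so for $c\in Z^0(\mathcal{X})$ the class $\xi\,pr_X^*[c]$ lies in $[Z^1(\mathcal{X}\times\PP^2)]$. It remains to apply (C) to $g$.
\cqfd

\subsection{An index theorem}

In this subsection $m=n+2$, so that $Y^{(n)}$ is a union of surfaces and $Y^{(n+1)}$ is a union of curves. Consider the $\Q$-vector spaces
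$$U=[Z^0(\mathcal{V})]\subset H^n(V),\qquad E=[Z^1(\mathcal{V})]\subset H^{n+2}(V).$$
By Lemma \ref{lepairing}, $Q(x,y)=\epsilon^{-1}\langle x,N^ny\rangle$ is a symmetric form on $E$ with rational values. Let $\omega$ be the class of a relatively ample line bundle on $\mathcal{V}$.

\begin{prop}\label{propsign}
Multiplication by $\omega$ embeds $U$ in $E$. The form $Q$ is positive definite on $\omega U$ and negative definite on its orthogonal complement in $E$.
\end{prop}
{\bf Proof.} Write $C^r=A^0(Y^{(r)})$ for the space of rational functions on the set of components of $Y^{(r)}$. For $c=(c_I)\in Z^0(\mathcal{V})$ we have
\begin{equation}\label{eqpos}
Q(\omega[c],\omega[c])=\sum_Ic_I^2\,(\omega^2\cdot I),
\end{equation}
which gives the assertions on $\omega U$.

Let now $D\in Z^1(\mathcal{V})$ be such that $[D]$ is orthogonal to $\omega U$, and consider the linear form $\phi(e)=D\cdot\omega e$ on $C^n$. It vanishes on $Z^0(\mathcal{V})$ by assumption. It vanishes on $\rho C^{n-1}$, because $D\cdot\rho(\omega e)=\tau D\cdot\omega e=0$ for $e\in C^{n-1}$. On the other hand, (B) applied to $N^n:E_2^{-n,2n}\rightarrow E_2^{n,0}$ says that
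$$\Ker(\rho:C^n\rightarrow C^{n+1})=Z^0(\mathcal{V})\oplus\rho C^{n-1}.$$
So $\phi$ vanishes on $\Ker\rho$. Next, for $e,\,e'\in C^n$, we have
$$\tau\rho e'\cdot\omega e=\sum_J(\rho e')_J(\rho e)_J\,(\omega\cdot J),$$
where $J$ runs through the components of $Y^{(n+1)}$. This form is positive definite on $C^n/\Ker\rho$. Hence there is $e'\in C^n$ such that $\phi(e)=\tau\rho e'\cdot\omega e$ for all $e$.

Put $D'=D-\tau\rho e'$. As $\rho^2=0$, we have $\tau\rho e'=\pm d_1(\rho e')$, with $\rho e'\in E_1^{-n-1,2n+2}$. Thus $D'\in Z^1(\mathcal{V})$ and $[D']=[D]$. By construction $D'$ has degree $0$ with respect to $\omega$ on each surface $I$. The Hodge index theorem gives $Q([D],[D])=D'\cdot D'\leq0$, with equality only if $D'$ is numerically trivial. In that case $D'=0$ in $H^2(Y^{(n)})$ since it is a divisor, and $[D]=0$.
\cqfd

In order to descend this along an alteration, we need the following lemma.

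\begin{lemm}\label{leperverse}
Let $\pi:V\rightarrow W$ be a generically finite surjective morphism between varieties of dimension $m$. Let $h$ be an ample class on $W$ and $\omega$ a divisor class on $V$. If $\gamma\in H^{m-2}(V)$ satisfies $\pi^*h\cdot\gamma=0$, then $\pi_*(\omega\gamma)=0$.
\end{lemm}
{\bf Proof.} By specialization we may assume that the ground field is $\overline{\F}_p$. By \cite[5.4.5]{bbd} we have $R\pi_*\Ql[m]\cong\oplus_i\mathcal{P}_i[-i]$, where the $\mathcal{P}_i$ are pure perverse sheaves on $W$. For $i\neq0$, the support of $\mathcal{P}_i$ is a proper closed subset. Write $\gamma=\sum_i\gamma_i$, with $\gamma_i\in H^{-2-i}(W,\mathcal{P}_i)$. Each $\gamma_i$ is killed by $h$. By the hard Lefschetz theorem \cite[5.4.10]{bbd}, $h$ is injective on $H^s(W,\mathcal{P}_i)$ for $s<0$. So $\gamma_i=0$ for $i>-2$.

The map $\pi_*\circ\omega$ is induced by a morphism $R\pi_*\Ql[m]\rightarrow\mathbb{Q}_{\ell,W}[m+2]$, whose $i$-th component belongs to ${\rm Hom}(\mathcal{P}_i,\mathbb{Q}_{\ell,W}[m][i+2])$. For $i<-2$ this group is zero, as both objects are perverse. For $i=-2$ it is zero as well, since $\mathbb{Q}_{\ell,W}[m]$ is simple with support $W$.
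\cqfd

\begin{prop}\label{propdescent}
Let $\pi:V\rightarrow W$ and $h$ be as in Lemma \ref{leperverse}, and defined over $F$. Assume that $\pi^*h$ extends to a globally generated line bundle on $\mathcal{V}$. If $\beta\in H^{n+2}(W)$ is nonzero and satisfies $h\beta=0$ and $\pi^*\beta\in E$, then
$$Q(\pi^*\beta,\pi^*\beta)<0.$$
\end{prop}
{\bf Proof.} We write $h$ also for $\pi^*h$, and we set
$$U_0=\{\gamma\in U,\ h\gamma=0\},\qquad\Lambda=hU+\omega U_0\subset E.$$
The form $Q$ is positive semidefinite on $hU$, by formula (\ref{eqpos}) with $h$ in place of $\omega$, and it is positive definite on $\omega U_0$. These two subspaces are orthogonal, because $h$ kills $U_0$. So their sum is direct, ${\rm dim}\,\Lambda={\rm dim}\,U$, and $Q$ is positive semidefinite on $\Lambda$.

The class $\pi^*\beta$ is orthogonal to $hU$ since $h\beta=0$. It is orthogonal to $\omega U_0$ by the projection formula, since $\pi_*(\omega U_0)=0$ by Lemma \ref{leperverse}. Suppose that $Q(\pi^*\beta,\pi^*\beta)\geq0$. Then $Q$ is positive semidefinite on $\Lambda+\Q\pi^*\beta$. By Proposition \ref{propsign}, such a subspace has dimension at most ${\rm dim}\,U$. Hence $\pi^*\beta\in\Lambda$, say $\pi^*\beta=h\gamma+\omega\gamma_0$ with $\gamma_0\in U_0$. Applying $\pi_*$ gives
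$$({\rm deg}\,\pi)\,\beta=h\,\pi_*\gamma.$$
It follows that $h^2\pi_*\gamma=0$. By the hard Lefschetz theorem on $W$, we get $\pi_*\gamma=0$. So $\beta=0$, a contradiction.
\cqfd

\subsection{Proof of the theorems}

{\bf Proof of Theorem \ref{theoineq}.} Write $\Gamma=\sum_ia_i\otimes b_i$, with $a_i\in T^n(X)$ and the $b_i$ linearly independent. Let
$$f:H^n(X)\rightarrow H^{n+2j}(W),\qquad f(\alpha)=\sum_i\langle\alpha,a_i\rangle b_i,$$
be the map induced by $\Gamma$. Define an endomorphism $u$ of $H^n(X)$ by
$$\langle u\alpha,\alpha'\rangle=(-1)^j\langle f\alpha,f\alpha'\rangle.$$
Explicitly, $u\alpha=(-1)^{n+j}\sum_{i,i'}\langle\alpha,a_i\rangle\langle b_i,b_{i'}\rangle a_{i'}$. Thus $u$ takes values in $T^n(X)$, and
\begin{equation}\label{eqtrace}
{\rm Tr}\,(u_{\mid T^n(X)})={\rm Tr}\,u=(-1)^j\sum_{i,i'}\langle a_i,a_{i'}\rangle\langle b_i,b_{i'}\rangle=(-1)^{n+j}\,\Gamma^2.
\end{equation}
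Choose a finitely generated field of definition $K$ for $X$, $W$, $h$ and a cycle representing $\Gamma$, large enough for its valuations to generate $T^n(X)$. Let $N=N_{\bar v}$ be attached to one of these valuations. It commutes with $f$ and $u$.

\begin{lemm}\label{leeigen}
The restriction of $u$ to $\im N^n\subset H^n(X)$ is semisimple, its eigenvalues are algebraic numbers all of whose complex conjugates are real and $\geq0$, and its kernel is killed by $f$.
\end{lemm}
{\bf Proof.} By Lemma \ref{lelocal} we may assume that everything is defined over $F=\F_q((t))$. Embed $W$ in a projective space, by a multiple of $h$ if $j=1$, and apply (D) to its closure and to a model of $X$. After extending $F$, we get alterations $\pi:V\rightarrow W$ and $\sigma:X'\rightarrow X$ with projective strictly semistable models $\mathcal{V}$ and $\mathcal{X}'$. If $j=1$, a multiple of $\pi^*h$ extends to a globally generated line bundle on $\mathcal{V}$.

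The endomorphism $u'$ attached to $f'=f\circ\sigma_*$ satisfies $u'\sigma^*=({\rm deg}\,\sigma)\,\sigma^*u$, and $f'\sigma^*=({\rm deg}\,\sigma)f$. As $\sigma^*$ is injective and commutes with $N$, it is enough to prove the lemma for $f'$. So we assume that $X$ has a projective strictly semistable model $\mathcal{X}$.

The space $Z^0(\mathcal{X})$ consists of functions on a finite set of points, and $c\cdot c'=\sum_xc_xc'_x$ is a scalar product on it. For reasons of weight, $\im N^n=N^nH^n(X)_{2n}$. By (\ref{eqtop}) and Lemma \ref{lepairing}, $N^n$ is therefore an isomorphism from $Z^0(\mathcal{X})\otimes\Ql$ to $\im N^n$, and we may study $u$ and $f$ on the first space. For $c,\,c'\in Z^0(\mathcal{X})$, we have
\begin{equation}\label{equ}
(uc)\cdot c'=\epsilon^{-1}\langle u[c],N^n[c']\rangle=\frac{(-1)^j}{{\rm deg}\,\pi}\,\epsilon^{-1}\langle\pi^*f[c],N^n\pi^*f[c']\rangle.
\end{equation}
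By Lemma \ref{lecorr}, $\pi^*f[c]$ and $\pi^*f[c']$ belong to $[Z^j(\mathcal{V})]$. By Lemma \ref{lepairing}, the right hand side of (\ref{equ}) is thus rational and symmetric in $c$ and $c'$. Hence $u$ preserves $Z^0(\mathcal{X})$ and is self-adjoint on it.

Take now $c'=c$, with $f[c]\neq0$. Then (\ref{equ}) is strictly positive: for $j=0$ it is a positive multiple of a nonzero sum of rational squares, and for $j=1$ this is Proposition \ref{propdescent}. So $u$ is a positive semidefinite symmetric operator on $Z^0(\mathcal{X})$, whose kernel is killed by $f$.
\cqfd

The space $T^n(X)$ is the sum of the $u$-stable subspaces $\im N_{\bar v}^n$. By the lemma, all the eigenvalues of $u$ on $T^n(X)$ are algebraic numbers whose conjugates are real and $\geq0$. Their sum is the rational number (\ref{eqtrace}), which is therefore $\geq0$. If it were $0$, all these eigenvalues would vanish. By the lemma again, $f$ would vanish on each $\im N_{\bar v}^n$, hence on $T^n(X)$. The $a_i$ would then be orthogonal to $T^n(X)$, so they would be $0$ by Lemma \ref{lenondeg}. This contradicts $\Gamma\neq0$.
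\cqfd

{\bf Proof of Theorem \ref{theomain}.} Let $d={\rm dim}\,X$ and $m={\rm dim}\,W$. Conjecture \ref{conjst} (i) is stable under products, and it implies that the K\"unneth projectors and the maps extracting the primitive components of a class are algebraic \cite[\S 2]{kleiman}. We have to prove (ii). We first show that for any nonzero algebraic class $\Gamma\in P^a(X)\otimes P^b(W)$,
\begin{equation}\label{eqbiprim}
(-1)^{(a+b)/2}\,\Gamma^2\,l^{d-a}h^{m-b}>0.
\end{equation}
For $a=0$ this is the assumption on $W$. Otherwise $a\geq\nu$, so that $b\leq a+3$. As $a+b$ is even, $b=a+2j$ with $j\leq1$. Let $X_a\subset X$ be a smooth complete intersection of dimension $a$ of divisors with classes proportional to $l$. By the weak Lefschetz theorem, $\Gamma$ restricts to a nonzero class in $T^a(X_a)\otimes H^b(W)$.

If $j<0$, the induced map $H^a(X_a)\rightarrow H^b(W)$ vanishes on $T^a(X_a)$, because $N_{\bar v}^a=0$ on $H^b(W)$. This is impossible by Lemma \ref{lenondeg}. So $j=0$ or $1$. Let $W_b\subset W$ be a smooth complete intersection of dimension $b$ of divisors with classes proportional to $h$. The restriction $\Gamma'$ of $\Gamma$ to $X_a\times W_b$ is nonzero. We have $h\Gamma'=0$, since $h^{m-b+1}\Gamma=0$ and the Gysin map from $H^{b+2}(W_b)$ to $H^{2m-b+2}(W)$ is injective. Theorem \ref{theoineq} applied to $\Gamma'$ now gives (\ref{eqbiprim}).

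It remains to pass from (\ref{eqbiprim}) to (ii), which is formal. The Lefschetz decompositions of the two factors give an orthogonal decomposition, compatible with $l$ and $h$,
$$H^*(X\times W)=\bigoplus_{a,b}P^a(X)\otimes P^b(W)\otimes_\Q S_{a,b},\qquad S_{a,b}=\Q[l,h]/(l^{d-a+1},h^{m-b+1}).$$
The ring $S_{a,b}$ is the rational cohomology ring of $\PP^{d-a}_{\mathbb{C}}\times\PP^{m-b}_{\mathbb{C}}$, and its primitive part for $l+h$ has dimension at most $1$ in each degree. A primitive class $\gamma\in A^r(X\times W)$ can thus be written
$$\gamma=\sum_{a,b}\Gamma_{a,b}\,\varphi_{a,b},$$
where $\varphi_{a,b}\in S_{a,b}$ is a nonzero primitive polynomial of degree $s=r-(a+b)/2$ and $\Gamma_{a,b}\in P^a(X)\otimes P^b(W)$ is algebraic. The number $(-1)^r\gamma^2(l+h)^{d+m-2r}$ is the sum over $a,\,b$ of the products
$$\Big((-1)^{(a+b)/2}\,\Gamma_{a,b}^2\,l^{d-a}h^{m-b}\Big)\Big((-1)^s\int_{\PP^{d-a}\times\PP^{m-b}}\varphi_{a,b}^2\,(l+h)^{d+m-2r}\Big).$$
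The second factor is positive by the Hodge--Riemann relations, and the first one is positive by (\ref{eqbiprim}) unless $\Gamma_{a,b}=0$.
\cqfd

\section{Examples and complements}\label{sec3}

\subsection{Complete intersections, curves and abelian varieties}

{\bf Proof of Proposition \ref{propex}.} Conjecture \ref{conjst} (i) is known for all these varieties \cite[\S 2 and its appendix]{kleiman}, so the point is to show that their primitive cohomology of positive degree is toric.

(a) Write $X$ as a very general member of $|\mathcal{O}_V(d)|$, where $V$ is a smooth complete intersection of dimension $n+1$ and $d\geq n+2$. The only primitive group of positive degree is $P^n(X)$. It is the vanishing cohomology, on which the monodromy acts irreducibly (\cite[5.5]{weil1}, \cite[4.2, 4.3]{weil2}), and it contains the image of every $N_{\bar v}$. So it suffices to find one $\bar v$ with $N_{\bar v}^n\neq0$.

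Choose linear forms $x_1,\ldots,x_d$ defining a simple normal crossing divisor on $V$. Let $v$ be the valuation obtained by blowing up the point $x_1\cdots x_d$ of $|\mathcal{O}_V(d)|$. By Lemma \ref{lelocal}, we may specialize $V$ and the $x_i$ to a finite field and compute the monodromy of a pencil
$$x_1\cdots x_d=tg,$$
where the divisor $\{g=0\}$ is transverse to all the intersections of the divisors $\{x_i=0\}$.

We get a projective strictly semistable model by blowing up the components of the special fibre one after the other. Indeed, near a point with $g=0$ where the equation is $x_1\cdots x_r=tg$, the resulting scheme is covered by charts indexed by $1\leq i\leq r$, in which
$$t=x_1\cdots x_{i-1}s,\qquad x_i=sw,\qquad g=w\,x_{i+1}\cdots x_r,$$
where $s$, $w$ and the $x_e$, $e\neq i$, are part of a system of coordinates. These formulas also show that no stratum of the special fibre $Y$ is contained in $\{g=0\}$. The strata are therefore the proper transforms of the linear sections of $V$ defined by the $x_i$. In particular any $n$ components of $Y$ meet along a connected curve.

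For $1\leq i\leq n+2$, choose a point $y_i$ lying on the components of $Y$ indexed by $\{1,\ldots,n+2\}\setminus\{i\}$. The cycle $c=\sum_i(-1)^iy_i$ satisfies $\tau c=0$, since each curve which occurs receives two points with opposite signs, and $\rho c=0$ as $Y^{(n+1)}$ is empty. By Lemma \ref{lepairing},
$$\langle[c],N^n[c]\rangle=\epsilon\,(n+2)\neq0.$$

(b) Suppose that a curve $X$ of genus $g$ has, at some divisorial valuation, a semistable reduction all of whose components are rational. Then $\im N\subset H^1(X)$ is isotropic of dimension $g$ by \cite[IX]{sga7}. As $T^1(X)$ contains this Lagrangian subspace and is nondegenerate by Lemma \ref{lenondeg}, we have $T^1(X)=H^1(X)$. This applies to an elliptic curve with $j\notin\overline{\F}_p$, by choosing a pole of $j$, and to a very general curve by \cite{dm}.

A very general principally polarized abelian variety $X$ has totally toric reduction at some divisorial valuation, and its monodromy group is Zariski dense in the symplectic group \cite[Ch. IV]{fc}. So each $P^a(X)$ is irreducible. At this valuation $L=N H^1(X)$ is Lagrangian, and the image of $N^a$ on $H^a(X)=\bigwedge^aH^1(X)$ is $\bigwedge^aL$. For $a\leq{\rm dim}\,X$ this is a nonzero subspace of $P^a(X)$. Hence $P^a(X)\subset T^a(X)$.
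\cqfd

\begin{rema}{\rm Theorem \ref{theomain} can be applied repeatedly, and no independence is required between the factors. Let $S'$ be any surface and $C'$ any curve. The standard conjectures hold for the sixfolds $S_1\times S_2\times S'$, where the $S_i$ are very general surfaces of degree $\geq4$ in $\PP^3$, and for the fivefolds $E_1\times E_2\times S'\times C'$, where the $E_i$ are elliptic curves with transcendental $j$-invariants. One may take $S_1=S_2$ or $E_1=E_2$.}
\end{rema}

\subsection{Second factors of arbitrary dimension}

For cycles of small codimension, all the hypotheses on $W$ can be dropped.

\begin{theo}\label{theoany}
Let $W$ be any variety.

(i) Let ${\rm dim}\,X=n\geq1$. An algebraic class in $T^n(X)\otimes H^n(W)$ which is numerically trivial is zero.

(ii) Let $C$ be a curve with $T^1(C)=H^1(C)$. The class of a numerically trivial cycle of codimension $2$ on $C\times W$ is the pull-back of the class of a numerically trivial cycle on $W$. Hence Conjecture \ref{conjD} holds in codimension $2$ for $C\times W$ if and only if it does for $W$.
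\end{theo}
{\bf Proof.} Let $m={\rm dim}\,W$ and let $h$ be a very ample class on $W$.

(i) Replacing $W$ by $W\times\PP^n$, we may assume $m\geq n$. The restriction of the class to the product of $X$ with a smooth linear section of $W$ of dimension $n$ has square $0$. It vanishes by Theorem \ref{theoineq}, and we conclude by the weak Lefschetz theorem.

(ii) Let $\Gamma$ be the class in question. The K\"unneth projectors of $C$ being algebraic, the components $\Gamma_i\in H^i(C)\otimes H^{4-i}(W)$ are algebraic and numerically trivial. The class $\Gamma_0$ comes from $W$, and $\Gamma_2$ is the product of a point by a numerically trivial divisor, hence is $0$. We have to show that $\Gamma_1=0$, and may assume $m\geq2$.

The inverse of $h^{m-1}:H^1(W)\rightarrow H^{2m-1}(W)$ is always algebraic \cite[Appendix to \S 2]{kleiman}. Applied to $h^{m-2}\Gamma_1$, it gives a numerically trivial divisor class on $C\times W$. Therefore $h^{m-2}\Gamma_1=0$, which settles the case $m=2$. If $m\geq3$, let $W_3\subset W$ be a smooth linear section of dimension $3$. As in the proof of (\ref{eqbiprim}), the restriction of $\Gamma_1$ to $C\times W_3$ is killed by $h$. Its square is $0$, so it vanishes by Theorem \ref{theoineq} with $n=j=1$. By the weak Lefschetz theorem, $\Gamma_1=0$.
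\cqfd

\end{document}
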